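\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
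\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Bounded regularity of secant varieties via divided powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N07, 13D02, 14C05}

\begin{document}

\begin{abstract}
Sam proved that, in characteristic zero, the $i$th syzygies of the $r$th secant variety of the $d$th Veronese re-embedding of a projective scheme have degrees bounded independently of $d$. We remove the hypothesis on the characteristic, and show that a single bound governs the entire resolution. Our main theorem states that, for any projective scheme $X$ over any field and any $r$, the Castelnuovo--Mumford regularity of the $r$th secant variety is bounded over all sufficiently ample embeddings of $X$. For general smooth complex varieties this was available only when $\dim X\le 2$ or $r\le 3$. The proof uses divided powers and connections, which also appear in work of Nagpal and Snowden on the cohomology of symmetric groups. We give applications to cactus varieties and to Hilbert functions.
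\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorem}

By a classical theorem of Mumford, a projective variety is cut out by quadrics once it is re-embedded by a high power of an ample line bundle. The rest of the resolution also stays under control: the regularity of the coordinate ring remains bounded as the power grows. One would like to know if secant varieties behave equally well. Their equations are unknown in almost all cases, even for Veronese embeddings of projective space, so an answer must be found without writing them down.

Let $X$ be a projective scheme over a field $\bk$, with a very ample line bundle $\cO(1)$. For a line bundle $L$ on $X$, put $V_L=\rH^0(X,L)$ and let $\Sec_r(L)$ be the image of the ring homomorphism
\[
\Sym(V_L)\to\Big(\bigoplus_{m\ge0}\rH^0(X,L^m)\Big)^{\otimes r},\qquad
v\mapsto\sum_{i=1}^r 1\otimes\cdots\otimes v\otimes\cdots\otimes 1 .
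\]
If $X$ is a variety and $L$ is very ample, this is the homogeneous coordinate ring of the $r$th secant variety, the closure of the union of the linear spans of $r$ points of $X$. The most general result on its syzygies is the following.

\begin{theorem}[Sam \cite{sam1,sam2}]\label{thm:sam}
Suppose $\bk$ has characteristic $0$, and fix $X$, $r$ and $i$. Then the degrees occurring in $\Tor_i^{\Sym(V_{\cO(d)})}(\Sec_r(\cO(d)),\bk)$ are bounded independently of $d$.
\end{theorem}

This leaves two questions open. The first is whether the theorem holds in positive characteristic, even for $i=1$. Its proof averages over all the symmetric groups, and Sam points out that the product he uses degenerates in characteristic $p$ \cite[\S3]{sam1}. The second is whether the regularity is bounded. The resolution gets longer as $d$ grows, so a bound for each $i$ does not decide this, in any characteristic. We answer both questions.

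\begin{theorem}[Main theorem]\label{thm:main}
Let $X$ be a projective scheme over an arbitrary field, and let $r\ge1$. There are integers $c$ and $d_1$ such that
\[
\reg\Sec_r(L)\le c
\]
for every $L=\cO(d)\otimes P$ with $d\ge d_1$ and $P$ nef. In other words, for all such $L$ and all $i$, the module $\Tor_i^{\Sym(V_L)}(\Sec_r(L),\bk)$ is concentrated in degrees $\le i+c$.
\end{theorem}

Finitely many values of $d$ do not affect boundedness, so Theorem~\ref{thm:sam} holds over every field, with a bound of the form $i+c$. In particular, the secant ideals are generated in bounded degree in every characteristic.

\begin{remark}
Regularity bounds were known in low dimension or low rank, in characteristic $0$. Ein, Niu and Park \cite{enp} determined the regularity for smooth curves, and asked for extensions of their results to higher dimension \cite[Problem~6.3]{enp}. Choi, Lacini, Park and Sheridan \cite[Theorem~A]{clps} obtained the bound $r(\dim X+1)$ for smooth complex $X$ and sufficiently positive $L$, provided that $\dim X\le2$ or $r\le3$; see also \cite{ap,cp}. These are the cases in which the Hilbert scheme of $r$ points is smooth, and in them those papers prove much more than boundedness. We know of no earlier bound for general $X$ and $r$, or even for all $r$ on $\bP^3$ over $\mathbf C$.
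\end{remark}

\begin{remark}
The constant must depend on $X$: for $X=\bP^N$ and $d>N$, the ring $\Sec_1(\cO(d))$ has regularity $N$.
\end{remark}

\subsection{Application: cactus varieties}

The proof applies to the union of the linear spans of any bounded family of finite subschemes (Theorem~\ref{thm:family}). In \S\ref{ss:cactus} we deduce:

\begin{theorem}\label{thm:cactus}
The conclusion of Theorem~\ref{thm:main} also holds for the $r$th cactus variety of $X$, for the join of $r$ fixed closed subschemes of $X$, and, if $X$ is smooth, for the tangential variety of $X$.
\end{theorem}

\subsection{Application: Hilbert functions}

In \S\ref{ss:hilb} we show that one polynomial computes the Hilbert functions of almost all the secant rings at once.

\begin{theorem}\label{thm:hilb}
There is a polynomial $\Phi\in\mathbf Q[x,y]$ such that $\dim_\bk\Sec_r(\cO(d))_n=\Phi(d,n)$ for all $d\ge d_1$ and $n>c$.
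\end{theorem}

\subsection{Overview of the proofs}

The method has parallels in the work of Nagpal and Snowden \cite{ns} on the cohomology of symmetric groups, where averaging is also unavailable. Their argument has three steps. They assemble the groups under study into one module over a divided power algebra. They control induced modules by a connection; this does not commute with module maps, but a suitable iterate does, because it kills the coefficients that appear in the Leibniz rule. Finally, they compare a general module with induced ones, up to smaller error terms. We use none of their theorems, but our proof has three loosely analogous steps.

\emph{Divided powers.} Let $B$ be the coordinate ring of $X$. The idea of treating all the rings $\Sym(B_d)$ at once, with symmetric tensors moving between them, is Sam's \cite{sam1,sam2}. We let the divided powers of $B_e$ act, which makes sense in any characteristic. This gives operators $\nabla_g$, for $g\in B_e$, that raise $d$ by $e$ and satisfy a Leibniz rule. The secant rings form a finitely generated module with such a connection. Our structural result (Theorem~\ref{thm:tame}) is that finitely generated modules of bounded rank are noetherian and have bounded regularity.

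\emph{Connections.} We pull modules back to the Hilbert scheme of $k$ points. There, locally, the connection identifies the coefficient rings for different $d$. The operators $\nabla_g$ are not linear over this common ring. However, if $g$ is constant along the finite subscheme, then the coefficient term in the Leibniz rule is trivial and $\nabla_g$ is linear. There are enough such $g$ to reduce noetherianity to Hilbert's basis theorem (Proposition~\ref{prop:noeth}).

\emph{Induced modules.} Resolving by induced modules now gives a vanishing theorem that is uniform in $d$. It implies that the passage to the Hilbert scheme and back only creates errors of smaller rank, and we conclude by induction on the rank. A final twisting argument passes from $\cO(d)$ to all sufficiently ample line bundles.

Several other ingredients are borrowed. Secant bundles over Hilbert schemes are classical; see \cite{bertram}. The stratification by cactus varieties is from \cite{bb}. Induction on a rank stratification by means of derived pushforwards appears in \cite{ss}. The Koszul complexes of \S\ref{ss:van} are an instance of Kempf's geometric technique \cite[Chapter~5]{weyman}. They are used in \cite{clps} together with the discriminant divisor of \S\ref{ss:disc} and Fujita vanishing on symmetric products. That paper needs a vanishing theorem for one particular line bundle, and notes that it fails in general. We only need vanishing for high powers of that line bundle. The price is that nilpotent thickenings of the lower strata appear, and the module theory is what handles them.

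\subsection{Open problems}

Our constant $c$ is not effective, and an explicit value would be of interest. We also do not show that, for $X=\bP^N$, it can be chosen independently of the characteristic.

For $X=\bP^N$ in characteristic $0$, Sam shows that the bound in Theorem~\ref{thm:sam} can be chosen independently of $N$. We do not prove this refinement in characteristic $p$, where the reduction to bounded $N$ by Schur functors is not available. Is it still true?

\subsection{Outline of paper}

We fix notation and recall some standard facts in \S\ref{s:bg}. Modules with connection are introduced in \S\ref{s:dp}, and their counterparts on the Hilbert scheme are studied in \S\ref{s:hilb}. We prove the structural result and the main theorem in \S\ref{s:main}. The applications are in \S\ref{s:app}.

\section{Background}\label{s:bg}

\subsection{Conventions}

The formation of $\Sec_r(L)$ commutes with field extension, and regularity and nefness are unaffected by it. We therefore assume that $\bk$ is algebraically closed. We fix $r\ge 1$, and let $B$ be the homogeneous coordinate ring of $X$ in the embedding given by $\cO(1)$. Graded modules over polynomial rings live in non-negative degrees, but need not be finitely generated.

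\subsection{Regularity}

Let $V$ be a finite dimensional vector space and $K$ a cochain complex of graded $\Sym(V)$-modules. Form the Koszul complex $K\otimes\lw^\bullet V$, where $\lw^aV$ has degree $a$ and cohomological degree $-a$. Put
\[
\reg K=\sup\{\,n+t : \rH^t(K\otimes\lw^\bullet V)_n\ne0\,\}.
\]
This is invariant under quasi-isomorphism. For a module it is the usual regularity, and a module is generated in degrees at most its regularity.

\begin{lemma}\label{lem:reg}
We have the following.
\begin{enumerate}
\item[(a)] In a short exact sequence of complexes, the regularity of each term is at most one more than the maximum of the other two.
\item[(b)] If $\rH^t(K)_n=0$ whenever $n+t>c$, then $\reg K\le c$.
\item[(c)] Let $C$ be a $\bk$-algebra, let $C\otimes V\to E$ be a surjection onto a projective $C$-module, and let $K$ be a complex of graded $\Sym_C(E)$-modules. If $\rH^t(K\otimes_C\lw^\bullet E)_n=0$ whenever $n+t>c$, then $\reg K\le c$.
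\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the long exact sequence. For (b), filter the Koszul complex by the exterior degree. For (c), write $C\otimes V=E\oplus E'$, where $E'$ is the kernel. Then $K\otimes\lw^\bullet V=(K\otimes_C\lw^\bullet E)\otimes_C\lw^\bullet E'$. The last factor is projective, has zero differential, and lives on the line $n+t=0$.
\end{proof}

A class of objects has the \textbf{two-out-of-three property} if it contains the third term of a short exact sequence whenever it contains the other two.

\subsection{Finite subschemes}\label{ss:finite}

If $Z\subset X$ has length at most $d+1$, then $B_d\to\rH^0(Z,\cO(d))$ is surjective. We fix $s\ge r$ such that $B_d=\rH^0(X,\cO(d))$ for $d\ge s$ and such that, for each $k\le r$, the map from $\Hilb^k(X)$ to the Grassmannian of $k$-dimensional quotients of $B_s$ is a closed immersion. Every large $s$ will do, by the construction of the Hilbert scheme \cite{groth}. Put $d_0=2s+1$.

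A linear functional $\varphi$ on $\rH^0(Z,\cO(d))$ is \textbf{degenerate} if the pairing $(a,b)\mapsto\varphi(ab)$ between $\cO(Z)$ and $\rH^0(Z,\cO(d))$ is not perfect. The left kernel of this pairing is an ideal. Hence $\varphi$ is degenerate if and only if it factors through a proper subscheme of $Z$. The schemes that admit a non-degenerate functional are the Gorenstein ones.

\subsection{Fujita's vanishing theorem}

We use the following result, valid in all characteristics.

\begin{theorem}[{\cite{fujita}; see also \cite[Theorem~1.5]{keeler}}]\label{thm:fujita}
Let $\cG$ be a coherent sheaf and $\cM$ an ample line bundle on a projective scheme over $\bk$. There is an integer $j_0$ such that $\rH^t(\cG\otimes\cM^j\otimes P)=0$ for all $t>0$, all $j\ge j_0$ and all nef line bundles $P$.
\end{theorem}

\section{Divided powers and connections}\label{s:dp}

\subsection{Generalities}

For a vector space $V$, let $\rD^n(V)=(V^{\otimes n})^{\fS_n}$ be the degree $n$ piece of the divided power algebra on $V$. As $\bk$ is infinite, it is spanned by the elements $v^{[n]}=v^{\otimes n}$. Put
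\[
\bT^n=\bigoplus_{e\ge0}B_e^{\otimes n},\qquad \bD^n=(\bT^n)^{\fS_n}=\bigoplus_{e\ge0}\rD^n(B_e).
\]
These are rings graded by $e$, in which $g^{[n]}h^{[n]}=(gh)^{[n]}$. For $n=0$ both are polynomial rings in one variable. We have $\Proj\bT^n=X^n$. By Noether's theorem on invariants, $\bD^n$ is a finitely generated algebra and $\bT^n$ is a finite module over it. The spaces $\bigoplus_d\Sym^n(B_d)$ and $\bigoplus_d\lw^n(B_d)$ are quotients of $\bT^n$ as $\bD^n$-modules, so they are finitely generated.

Restriction from $\fS_{m+n}$ to $\fS_m\times\fS_n$ gives an inclusion $\rD^{m+n}(B_e)\subset\rD^m(B_e)\otimes\rD^n(B_e)$, which sends $g^{[m+n]}$ to $g^{[m]}\otimes g^{[n]}$. So if $Q$ is a graded $\bD^m$-module and $Q'$ is a graded $\bD^n$-module, then $Q\# Q'=\bigoplus_dQ_d\otimes Q'_d$ is a graded $\bD^{m+n}$-module.

\begin{lemma}\label{lem:segre}
If $Q$ and $Q'$ are finitely generated, then so is $Q\# Q'$.
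\end{lemma}

\begin{proof}
Grade the noetherian $\bD^m\otimes\bD^n$-module $Q\otimes Q'$ by the difference of the two degrees. Its degree zero part $Q\# Q'$ is then a noetherian module over the degree zero subring $\bD^m\#\bD^n$. This subring lies between $\bD^{m+n}$ and $\bT^{m+n}$, so it is finite over $\bD^{m+n}$.
\end{proof}

\subsection{Connections}

For $d\ge d_0$ put $\bA_d=\Sym(B_d)$. For $g\in B_e$, let $\nabla_g\colon\bA_d\to\bA_{d+e}$ be the ring homomorphism induced by multiplication by $g$. In degree $n$, it is the action of $g^{[n]}$.

\begin{definition}\label{def:module}
An \textbf{$\bA$-module with connection}, or simply an \textbf{$\bA$-module}, consists of graded $\bA_d$-modules $M_d=\bigoplus_nM_{d,n}$ for $d\ge d_0$, together with a graded $\bD^n$-module structure on $M_{*,n}=\bigoplus_dM_{d,n}$ for each $n$, subject to the following condition. Writing $\nabla_g$ for the operator that acts on $M_{*,n}$ by $g^{[n]}$, we have
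\begin{equation}\label{eq:leibniz}
\nabla_g(fx)=\nabla_g(f)\nabla_g(x)
\end{equation}
for all homogeneous $g\in B$, all $f\in\bA_d$ and all $x\in M_d$. We call $n$ the \textbf{degree} and $d$ the \textbf{level}.
\end{definition}

Equation \eqref{eq:leibniz} is a Leibniz rule in generating function form. Indeed, if we expand $\nabla_{h+\lambda g}=\sum_i\lambda^i\partial_i$ for $\lambda\in\bk$, it reads $\partial_i(fx)=\sum_{a+b=i}\partial_a(f)\partial_b(x)$. Since the $g^{[n]}$ span $\bD^n$, a map or a subspace respects the $\bD^n$-structures as soon as it respects all the $\nabla_g$. The $\bA$-modules form an abelian category, and $\bA$ is an object of it.

\subsection{Induced modules}

Let $Q$ be a graded $\bD^u$-module living in levels $\ge d_0$. For an $\bA$-module $M$, define $M\otimes Q$ by $(M\otimes Q)_{*,n+u}=M_{*,n}\# Q$. The \textbf{induced module} on $Q$ is $\cI(Q)=\bA\otimes Q$. By \eqref{eq:leibniz}, a map $\cI(Q)\to M$ is the same as a map of graded $\bD^u$-modules $Q\to M_{*,u}$.

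We say that $M$ is \textbf{finitely generated} if it is a quotient of a finite direct sum of modules $\cI(Q)$ with $Q$ finitely generated. We say that $M$ is \textbf{degreewise finite} if each $M_{*,n}$ is a finitely generated $\bD^n$-module; this passes to submodules and quotients. Finally, $M$ has \textbf{bounded regularity} if $\reg M_d$ is bounded above independently of $d$. By Lemma~\ref{lem:reg}(a), this last condition has the two-out-of-three property.

\begin{lemma}\label{lem:fg}
An $\bA$-module $M$ is finitely generated if and only if it is degreewise finite and the $M_d$ are generated in degrees bounded independently of $d$.
\end{lemma}

\begin{proof}
If $Q$ is finitely generated, then $\cI(Q)$ satisfies both conditions by Lemma~\ref{lem:segre}. Conversely, if the $M_d$ are generated in degrees $\le c$, then $M$ is a quotient of $\bigoplus_{u\le c}\cI(M_{*,u})$.
\end{proof}

\subsection{Rank}

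For $0\le k\le r$, let $\fc_{k,d}\subset\bA_d$ be the ideal of polynomials that vanish at every $\varphi\in B_d^*$ factoring through $\rH^0(Z,\cO(d))$ for some $Z\subset X$ of length at most $k$. This is the ideal of the $k$th cactus variety. If $\varphi$ factors through $Z$ then so does $v\mapsto\varphi(gv)$, so these ideals form a submodule $\fc_k$ of $\bA$. Note that $\fc_0$ is the part of $\bA$ of positive degree.

An $\bA$-module $M$ has \textbf{rank $\le k$} if there is an integer $m$, independent of $d$, such that $\fc_{k,d}^mM_d=0$ for all $d$. This condition is closed under submodules, quotients and extensions. We write $\cC_k$ for the class of finitely generated modules of rank $\le k$.

\section{Modules on the Hilbert scheme}\label{s:hilb}

\subsection{Generalities}

Fix $1\le k\le r$. Let $Y$ be the closure in $\Hilb^k(X)$ of the set of Gorenstein subschemes, with its reduced structure. Let $\cZ\subset Y\times X$ be the universal family, and let $E_d$ be the pushforward of $\cO_\cZ(d)$ to $Y$, a vector bundle of rank $k$. For $d\ge s$ we have an exact sequence of vector bundles
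\[
0\to\cK_d\to B_d\otimes\cO_Y\to E_d\to0 .
\]
Put $\cS_d=\Sym(E_d)$. The scheme $\Spec\cS_d$ is reduced, and its closed points are the pairs $(Z,\varphi)$ with $Z\in Y$ and $\varphi\in\rH^0(Z,\cO(d))^*$. A functional that factors through a scheme of length $k$ is either non-degenerate on it or factors through a shorter one. Therefore
\begin{equation}\label{eq:cactus}
\fc_{k,d}=\fc_{k-1,d}\cap\ker\big(\bA_d\to\rH^0(Y,\cS_d)\big).
\end{equation}

An affine open $U\subset Y$ is \textbf{small} if some $\ell\in B_1$ has no zero on $\cZ_U$. Small opens cover $Y$, and the intersection of two of them is small. Over a small open, $\nabla_\ell\colon\cS_d\to\cS_{d+1}$ is an isomorphism.

Let $\cN$ be the norm of $\cO_\cZ(1)$ along $\cZ\to Y$. Then $\det E_{d+1}=\det E_d\otimes\cN$, and for $\ell\in B_1$ the determinant of $\ell\colon E_d\to E_{d+1}$ is the norm of $\ell$, a section of $\cN$. These sections span a base point free subspace $V_\cN\subset\rH^0(\cN)$. Put $\cM=(\det E_s)^2$, which is ample by the choice of $s$, and
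\[
\cL_d=\det E_s\otimes\det E_{d-s}=\cM\otimes\cN^{d-2s}.
\]

An \textbf{$\cS$-module} $\cF$ is defined as in Definition~\ref{def:module}, except that each $\cF_{d,n}$ is a coherent sheaf on $Y$, each $\cF_d$ is a graded $\cS_d$-module, and $\bD^n$ acts $\cO_Y$-linearly. It is \textbf{induced} if it has the form $\cS\otimes Q\otimes\cM^{-a}$, where $Q$ is a finitely generated $\bD^u$-module and $a\ge0$. It is \textbf{finitely generated} if it is a quotient of a finite sum of induced modules.

The sections $\cF(U)$ and the cohomology groups $\rH^t(\cF)=\rH^t(Y,\cF)$ are $\bA$-modules. If $\cF$ is finitely generated, then $\cF_{*,n}$ is a coherent sheaf on $Y\times\Spec\bD^n$ by Lemma~\ref{lem:segre}. As $Y$ is projective, $\rH^t(\cF)$ is then degreewise finite.

\subsection{Horizontal operators}

The next proposition is the heart of the paper.

\begin{proposition}\label{prop:noeth}
A finitely generated $\cS$-module satisfies the ascending chain condition, and all of its submodules are finitely generated.
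\end{proposition}

\begin{proof}
Let $\cF$ be any $\cS$-module. Each $\cF_{d,n}$ is a quotient of a sum of sheaves $\cM^{-a}$, and a map $\cM^{-a}\to\cF_{d,n}$ extends to a map $\cS\otimes\bD^n(-d)\otimes\cM^{-a}\to\cF$. So $\cF$ is the sum of its finitely generated submodules, and only the chain condition needs proof. It suffices to treat an induced module, and to work over a small open $U=\Spec C$ on which $\cM$ is trivial. Choose $\ell\in B_1$ with no zero on $\cZ_U$. Use $\nabla_\ell$ to identify all the rings $\cS_d(U)$ with the single noetherian $C$-algebra $\Lambda=\cS_{d_0}(U)$. The sections of our module over $U$ are then $\Lambda\otimes_C(C\otimes Q)$, where $Q$ is a finitely generated $\bD^u$-module.

For $g\in C\otimes B_e$, the $n$th tensor power of $g$ over $C$ is an element $g^{[n]}$ of $C\otimes\rD^n(B_e)$. We thus have an operator $\nabla_g$ that preserves the sections of every submodule. It acts by
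\[
\nabla_g(f\otimes x)=\nabla_g(f)\otimes g^{[u]}x\qquad(f\in\cS_d(U),\ x\in C\otimes Q_d),
\]
where $\nabla_g\colon\cS_d(U)\to\cS_{d+e}(U)$ is induced by multiplication by $g|_{\cZ_U}$. Call $g$ \textbf{horizontal} if it agrees with $\ell^e$ on $\cZ_U$. In that case $\nabla_g$ is the identity on $\Lambda$. So on our module it is the $\Lambda$-linear operator $1\otimes g^{[u]}$.

We claim that the elements $g^{[u]}$, for $g$ horizontal of positive degree, have no common zero on $\Proj(C\otimes\bT^u)=U\times X^u$. Let $(z,y_1,\dots,y_u)$ be a closed point, and let $J\subset C\otimes B$ be the homogeneous ideal of $\cZ_U$. The horizontal elements of degree $e$ form the affine space $\ell^e+J_e$ over $\bk$. If $(z,y_i)\in\cZ$, then none of them vanishes at $(z,y_i)$. If $(z,y_i)\notin\cZ$ and $e$ is large, then $J_e$ does not vanish at $(z,y_i)$, so the horizontal elements vanishing there form a proper affine subspace. As $\bk$ is infinite, some horizontal $g$ is non-zero at all the points $(z,y_i)$. This proves the claim.

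By quasi-compactness, finitely many such elements $g_1^{[u]},\dots,g_m^{[u]}$ have no common zero. The quotient of $C\otimes\bT^u$ by them is then a finite $C$-module. By the graded Nakayama lemma, $C\otimes\bT^u$ is finite over the $C$-subalgebra they generate, and hence so are $C\otimes\bD^u$ and $C\otimes Q$. Thus $\Lambda\otimes_C(C\otimes Q)$ is a finite module over the polynomial ring $\Lambda[\xi_1,\dots,\xi_m]$, where $\xi_i$ acts by $\nabla_{g_i}$. The sections of any $\cS$-submodule form a submodule over this noetherian ring, and the result follows.
\end{proof}

\begin{corollary}\label{cor:koszul}
Let $\cF$ be a finitely generated $\cS$-module. There is an integer $n_0\ge 0$ such that, for all $d$, the Koszul complex $\cF_d\otimes\lw^\bullet E_d$ is exact in degrees $>n_0$. In particular, $\cF(U)$ has bounded regularity for every small $U$.
\end{corollary}

\begin{proof}
As $d$ varies, the sheaves $\cF_d\otimes\lw^aE_d$ form an $\cS$-module. It is a quotient of $\cF\otimes\bigoplus_d\lw^aB_d$, so it is finitely generated by Lemma~\ref{lem:segre}, and it vanishes for $a>k$. The Koszul differentials are maps of $\cS$-modules by \eqref{eq:leibniz}. By Proposition~\ref{prop:noeth}, the homology modules are finitely generated. They are killed by $E_d$, so they vanish in large degrees. The last assertion follows from Lemma~\ref{lem:reg}(c).
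\end{proof}

\subsection{A vanishing theorem}\label{ss:van}

\begin{proposition}\label{prop:van}
Let $\cF$ be a finitely generated $\cS$-module. If $j$ is sufficiently large, then the following hold for all $d\ge d_0$.
\begin{enumerate}
\item[(a)] $\rH^t(\cF_d\otimes\cL_d^j)=0$ for $t>0$.
\item[(b)] The map $\bA_d\otimes\rH^0(\cL_d^j)\to\rH^0(\cS_d\otimes\cL_d^j)$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $a\ge0$. Multiplication by $g\in B_e$ takes $\cK_d$ into $\cK_{d+e}$. Hence
\[
\bigoplus_{d\ge d_0,\ b\ge0}\lw^a\cK_d\otimes\cN^b\ \subset\ \bigoplus_{d\ge d_0,\ b\ge0}\lw^aB_d\otimes\cN^b
\]
is an inclusion of modules over $\cO_Y\otimes\bD^a\otimes\Sym(V_\cN)$. The right side is finitely generated. So the left side is a coherent sheaf on the product of $Y$ with the spectrum of the noetherian ring $\bD^a\otimes\Sym(V_\cN)$. Apply Serre vanishing to it, for each of the finitely many $a\le\dim Y$. We obtain an integer $j_1$ such that
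\[
\rH^t(\lw^a\cK_d\otimes\cM^j\otimes\cN^b)=0\qquad\text{for } t>0,\ a\le\dim Y,\ j\ge j_1,\ d\ge d_0,\ b\ge0 .
\]

Let $\cG=\cM^j\otimes\cN^b$ with $j\ge j_1$ and $b\ge0$. The Koszul resolution $\bA_d\otimes\lw^\bullet\cK_d\to\cS_d$ gives $\rH^t(\cS_d\otimes\cG)$ a filtration by subquotients of the groups $\bA_d\otimes\rH^{t+a}(\lw^a\cK_d\otimes\cG)$. For $t\ge0$, these vanish unless $t=a=0$: either $a\le\dim Y$, or else $t+a>\dim Y$. This proves (b), and proves (a) for induced modules.

For general $\cF$ we prove (a) by descending induction on $t$, the case $t>\dim Y$ being trivial. Write $\cF=\cP/\cF'$, where $\cP$ is a finite sum of induced modules. Then $\cF'$ is finitely generated by Proposition~\ref{prop:noeth}. For large $j$, the group $\rH^t(\cF_d\otimes\cL_d^j)$ embeds in $\rH^{t+1}(\cF'_d\otimes\cL_d^j)$, which vanishes for large $j$ by induction.
\end{proof}

\subsection{The discriminant}\label{ss:disc}

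The determinant of the pairing $E_s\otimes E_{d-s}\to E_d$ is a map $\theta\colon\cL_d\to\Sym^k(E_d)$. Let $\cJ_d\subset\cS_d$ be the ideal generated by its image. A closed point $(Z,\varphi)$ lies in the zero locus of $\cJ_d$ if and only if $\varphi$ is degenerate. By the definition of $Y$, this locus contains no irreducible component of the reduced scheme $\Spec\cS_d$. So $\theta$ is locally a non-zero-divisor, and
\begin{equation}\label{eq:theta}
\theta^j\colon\cS_d\otimes\cL_d^j\to\cJ_d^j
\end{equation}
is an isomorphism for all $j$.

\begin{lemma}\label{lem:disc}
We have the following.
\begin{enumerate}
\item[(a)] There is an integer $m$ such that $\fc_{k-1,d}^m\,\cS_d\subset\cJ_d$ for all $d$.
\item[(b)] If $j$ is sufficiently large then, for all $d$, the ideal $\rH^0(\cJ_d^j)$ is contained in the image of $\bA_d\to\rH^0(\cS_d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A degenerate functional factors through a scheme of length $<k$. So $\fc_{k-1,d}\,\cS_d$ lies in the radical of $\cJ_d$. Over a small open, the isomorphism $\nabla_\ell\colon\cS_d\to\cS_{d+1}$ takes $\cJ_d$ onto $\cJ_{d+1}$. Since finitely many small opens cover $Y$, there is one $m$ such that $(\sqrt{\cJ_d})^m\subset\cJ_d$ for all $d$.

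(b) For $d\ge 2s$, let $T_d\subset\rH^0(\cL_d)$ be the image of $\lw^kB_s\otimes\lw^kB_{d-s}$. The map $\theta$ sends the section $(v_1\wedge\dots\wedge v_k)\otimes(w_1\wedge\dots\wedge w_k)$ to the image of the minor $\det(v_aw_b)\in\Sym^k(B_d)$. So $\theta(T_d)$ lies in the image of $\bA_d$. By \eqref{eq:theta} and Proposition~\ref{prop:van}(b), it now suffices to show that products of $j$ elements of $T_d$ span $\rH^0(\cL_d^j)$.

Multiplying all the $w_b$ by a linear form multiplies the section by its norm, so $T_d\supset T_{2s}\cdot V_\cN^{\,d-2s}$. The linear system $T_{2s}\subset\rH^0(\cM)$ defines a closed immersion by the choice of $s$, and $V_\cN$ is base point free. Together they embed $Y$ in a product of two projective spaces. Applying Theorem~\ref{thm:fujita} to the ideal sheaf of $Y$, we see that
\[
\Sym^j(T_{2s})\otimes\Sym^b(V_\cN)\to\rH^0(\cM^j\otimes\cN^b)
\]
is surjective once $j$ and $b$ are both large. Take $b=(d-2s)j$, which is at least $j$ because $d\ge d_0$.
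\end{proof}

\begin{proposition}\label{prop:error}
Let $\cF$ be a finitely generated $\cS$-module.
\begin{enumerate}
\item[(a)] For $t>0$, the $\bA$-module $\rH^t(\cF)$ has rank $\le k-1$.
\item[(b)] Let $N\subset\rH^0(\cF)$ be a finitely generated $\bA$-submodule that generates $\cF$. Then $\rH^0(\cF)/N$ has rank $\le k-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $m$ as in Lemma~\ref{lem:disc}(a), and take $j$ large enough for Proposition~\ref{prop:van} and Lemma~\ref{lem:disc}(b). Let $f\in\fc_{k-1,d}^{mj}$. Its image in $\rH^0(\cS_d)$ lies in $\rH^0(\cJ_d^j)$, so by \eqref{eq:theta} it equals $\theta^j(f')$ for a section $f'$ of $\cS_d\otimes\cL_d^j$.

(a) Multiplication by $f$ on $\cF_d$ factors as $\cF_d\xrightarrow{f'}\cF_d\otimes\cL_d^j\xrightarrow{\theta^j}\cF_d$. The middle term has no higher cohomology, so $f$ kills $\rH^t(\cF_d)$.

(b) We have $f\cdot\rH^0(\cS_d)\subset\rH^0(\cJ_d^j)$, which lies in the image of $\bA_d$. So the cokernel of $\bA\to\rH^0(\cS)$ has rank $\le k-1$. Choose a surjection $F\to N$, where $F=\bigoplus_i\cI(Q_i)$ is a finite sum and each $Q_i$ is finitely generated. Put $\cP=\bigoplus_i\cS\otimes Q_i$. Then the cokernel $F'$ of $F\to\rH^0(\cP)$ also has rank $\le k-1$. The map $\cP\to\cF$ is surjective, and its kernel $\cF'$ is finitely generated by Proposition~\ref{prop:noeth}. We have an exact sequence
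\[
F'\to\rH^0(\cF)/N\to\rH^1(\cF'),
\]
and the last term has rank $\le k-1$ by (a).
\end{proof}

\section{Finiteness and regularity}\label{s:main}

\subsection{Modules of bounded rank}

\begin{theorem}\label{thm:tame}
Let $0\le k\le r$ and $M\in\cC_k$. Then every submodule of $M$ is finitely generated and has bounded regularity.
\end{theorem}

\begin{proof}
Call an $\bA$-module \textbf{tame} if it is degreewise finite and all of its submodules have bounded regularity. Tame modules are closed under submodules, quotients and extensions, and are finitely generated by Lemma~\ref{lem:fg}. We show by induction on $k$ that the modules in $\cC_k$ are tame. A module in $\cC_0$ vanishes in large degrees, so it is tame by Lemma~\ref{lem:reg}(b). Now let $k\ge1$, and use the notation of \S\ref{s:hilb}. Let $\cF$ be any finitely generated $\cS$-module.

\emph{Step 1: $\rH^t(\cF)\in\cC_{k-1}$ for $t>0$, and $\rH^0(\cF)$ is finitely generated and has bounded regularity.} Consider the alternating \v Cech complex of $\cF$ for a finite cover by small opens. It is a bounded complex of $\bA$-modules, and its terms have bounded regularity by Corollary~\ref{cor:koszul}. We show by descending induction on $t$ that the module of $t$-cocycles has bounded regularity. This is trivial for large $t$. Suppose it holds for some $t\ge0$. Then the quotient $\rH^t(\cF)$ is generated in bounded degree. It is degreewise finite, so it is finitely generated. If $t>0$, it belongs to $\cC_{k-1}$ by Proposition~\ref{prop:error}(a), and is therefore tame. By the two-out-of-three property, the $t$-coboundaries, and then the $(t-1)$-cocycles, have bounded regularity. This proves the claim.

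\emph{Step 2: $\rH^0(\cF)$ is tame.} Let $N\subset\rH^0(\cF)$ be a submodule, and let $\cF'\subset\cF$ be the $\cS$-submodule that it generates. By Proposition~\ref{prop:noeth}, $\cF'$ is finitely generated, and is already generated by some finitely generated submodule $N'\subset N$. Consider the exact sequence
\begin{equation}\label{eq:sat}
0\to N\to\rH^0(\cF')\to N''\to0 .
\end{equation}
The module $N''$ is finitely generated by Step 1. It is a quotient of $\rH^0(\cF')/N'$, so it has rank $\le k-1$ by Proposition~\ref{prop:error}(b). Thus $N''\in\cC_{k-1}$. The second and third terms of \eqref{eq:sat} have bounded regularity, and so $N$ does too.

\emph{Step 3: conclusion.} For finitely generated $Q$, equation \eqref{eq:cactus} gives an injection
\begin{equation}\label{eq:inj}
(\bA/\fc_k)\otimes Q\to\big((\bA/\fc_{k-1})\otimes Q\big)\oplus\rH^0(\cS\otimes Q).
\end{equation}
The target is tame. Hence every finitely generated module killed by $\fc_k$ is tame. In particular, $\bA/\fc_k$ has bounded regularity, so $\fc_k$ is generated in bounded degree. Now let $M\in\cC_k$. The submodules $\fc_k^iM$ are degreewise finite and generated in bounded degree, so they are finitely generated. They form a finite filtration of $M$ whose graded pieces are tame. Hence $M$ is tame.
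\end{proof}

The proof gives the following d\'evissage principle.

\begin{corollary}\label{cor:dev}
Let $1\le k\le r$. Suppose that a class of $\bA$-modules has the two-out-of-three property, contains $\cC_{k-1}$, and contains $\cF(U)$ for every finitely generated $\cS$-module $\cF$ and every small open $U$. Then it contains $\cC_k$.
\end{corollary}

\begin{proof}
The descending induction in Step 1 shows that the class contains every $\rH^0(\cF)$. By \eqref{eq:sat}, it contains all submodules of these. Since $\cC_{k-1}$ is closed under submodules, the class contains every submodule of a finite sum of targets of maps \eqref{eq:inj}. A finitely generated module killed by $\fc_k$ is a quotient of one such submodule by another, so it is in the class. Now use the filtration in Step 3.
\end{proof}

\subsection{Twisting by a line bundle}

Let $L$ be a line bundle on $X$. Let $\Omega$ be the set of homogeneous $h\in B$ of positive degree such that $L$ is trivial on the affine open $X_h$ where $h\neq0$. This set is closed under products, and every finite subset of $X$ lies in $X_h$ for some $h\in\Omega$. Put $X^{(n)}=\Proj\bD^n=X^n/\fS_n$. It is covered by the affine opens
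\[
X_h^{(n)}=\{h^{[n]}\ne0\}=\Spec\rD^n(\cO(X_h)),\qquad h\in\Omega .
\]
There is a line bundle $L^{(n)}$ on $X^{(n)}$ defined as follows. A generator $\tau$ of $L$ on $X_h$ gives a generator $\tau^{[n]}$ on $X_h^{(n)}$, and $(a\tau)^{[n]}=a^{[n]}\tau^{[n]}$ for a unit $a$. Its pullback under the finite surjection $q\colon X^n\to X^{(n)}$ is $L^{\boxtimes n}$. So $L^{(n)}$ is ample if $L$ is ample, and nef if $L$ is nef.

Let $M$ be any $\bA$-module. The $\bD^n$-module $M_{*,n}$ defines a quasi-coherent sheaf $\widetilde M_n$ on $X^{(n)}$. Its sections over $X_h^{(n)}$ form the degree $n$ piece of
\[
M(h)=\varinjlim_i M_{i\deg h},
\]
where the limit is taken along $\nabla_h$. By \eqref{eq:leibniz}, $M(h)$ is a graded module over $\bA(h)=\Sym(\cO(X_h))$. Let $M^L(h)=\bigoplus_nM(h)_n\,\tau^{[n]}$ be the sum of the sections of the sheaves $\widetilde M_n\otimes L^{(n)}$ over the opens $X_h^{(n)}$. We let $v\in V_L$ act on it by
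\[
v\cdot(x\,\tau^{[n]})=\big((v/\tau)\cdot x\big)\,\tau^{[n+1]} .
\]
This does not depend on $\tau$, because \eqref{eq:leibniz} gives $a^{[n+1]}(b\cdot x)=(ab)\cdot a^{[n]}x$ for $a,b\in\cO(X_h)$. It is also compatible with restriction from $X_h$ to $X_{hh'}$.

Let $\Gamma_L(M)$ be the \v Cech complex whose $t$th term is $\prod_{h_0,\dots,h_t\in\Omega}M^L(h_0\cdots h_t)$, with the product taken in each degree. Then $\Gamma_L$ is an exact functor from $\bA$-modules to complexes of graded $\Sym(V_L)$-modules, and
\begin{equation}\label{eq:cech}
\rH^t(\Gamma_L(M))_n=\rH^t(X^{(n)},\widetilde M_n\otimes L^{(n)}).
\end{equation}
This group vanishes for $t>n\dim X$. Call $L$ \textbf{separating} if $V_L\to\rH^0(Z,L)$ is surjective for all $Z\subset X$ of length at most $r$.

\begin{proposition}\label{prop:twist}
Let $M\in\cC_r$. Then $\reg\Gamma_L(M)$ is bounded above as $L$ ranges over the separating line bundles.
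\end{proposition}

\begin{proof}
The class of $\bA$-modules satisfying the conclusion has the two-out-of-three property. If $M$ vanishes in degrees $>n_0$, then $\reg\Gamma_L(M)\le n_0(1+\dim X)$ by \eqref{eq:cech} and Lemma~\ref{lem:reg}(b). So the class contains $\cC_0$. By Corollary~\ref{cor:dev} and induction on $k$, it remains to treat $N=\cF(U)$, where $\cF$ is a finitely generated $\cS$-module and $U=\Spec C$ is small.

Put $E^L=\rH^0(\cZ_U,L)$. This is a projective $C$-module, and it is a quotient of $C\otimes V_L$ because $L$ is separating. The action of $C\otimes\cO(X_h)$ on $N(h)$ factors through $E(h)=\cO(\cZ_U\cap(U\times X_h))$. So $\Gamma_L(N)$ is a complex of $\Sym_C(E^L)$-modules. Let $n_0$ be as in Corollary~\ref{cor:koszul}; it does not depend on $L$. We claim that
\[
K=\Gamma_L(N)\otimes_C\lw^\bullet E^L
\]
is exact in each degree $n>n_0$.

We check this after localizing the cohomology at a closed point $z\in U$. Choose a finite subset $\Omega'\subset\Omega$, consisting of forms with no zero on $\cZ_z$, such that any $n$ points of $X$ lie in $X_h$ for some $h\in\Omega'$. This is possible because $X^n$ is quasi-compact. The \v Cech complex for $\Omega'$ also computes \eqref{eq:cech} in degrees $\le n$, so we may use it in place of $\Gamma_L(N)$. Its terms are finite products, which commute with localization at $z$. Let $h$ be a product of elements of $\Omega'$. After localizing at $z$, the form $h$ has no zero on $\cZ$, so $E^L=\tau\cdot E(h)$. The Koszul complex $N^L(h)\otimes_C\lw^\bullet E^L$ therefore becomes isomorphic to $N(h)\otimes_C\lw^\bullet E(h)$. The latter is a direct limit of the complexes $(\cF_d\otimes\lw^\bullet E_d)(U)$, so it is exact in degree $n$. Since the Koszul complexes have finite length, the claim follows.

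For $n\le n_0$, we have $\rH^t(K)_n=0$ when $t>n_0\dim X$, by \eqref{eq:cech}. Lemma~\ref{lem:reg}(c) now gives $\reg\Gamma_L(N)\le n_0(1+\dim X)$.
\end{proof}

\subsection{Proof of main theorem}

A \textbf{family of finite schemes in $X$} consists of a scheme $W$ of finite type over $\bk$, a finite flat map $\pi\colon Z\to W$ of degree at most $r$, and a map $f\colon Z\to X$. For a line bundle $L$ on $X$, let $R_L$ be the image of
\[
\Sym(V_L)\to\rH^0\big(W,\Sym(\pi_*f^*L)\big).
\]
If $W$ is reduced and $L$ is very ample, then $R_L$ is the coordinate ring of the closure of the union of the linear spans of the schemes $f(Z_w)$. The formation of $R_L$ commutes with field extension, so the following theorem holds over any field.

\begin{theorem}\label{thm:family}
For any family of finite schemes in $X$, there are integers $c$ and $d_1$ such that $\reg R_L\le c$ whenever $L=\cO(d)\otimes P$ with $d\ge d_1$ and $P$ nef.
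\end{theorem}

\begin{proof}
Replacing $W$ by the disjoint union of the members of a finite affine cover does not change $R_L$, so we may assume $W=\Spec C$. Put $T_L=\Sym_C\rH^0(Z,f^*L)$. The rings $T_{\cO(d)}$ form an $\bA$-module $T$, on which $\nabla_g$ is induced by multiplication by $g$. Let $R$ be the image of $\bA\to T$. It is a quotient of $\bA$, so it is finitely generated.

A closed point of $\Spec T_{\cO(d)}$ gives a functional on $B_d$ that factors through some $f(Z_w)$, a scheme of length at most $r$. So $\fc_{r,d}$ maps into the nilradical of $T_{\cO(d)}$. This nilradical is generated by the nilradical of $C$, so its order of nilpotence is bounded independently of $d$. Hence $R\in\cC_r$. By Proposition~\ref{prop:twist}, there is $c\ge0$ with $\reg\Gamma_L(R)\le c$ for all separating $L$.

Let $\rho\colon\Sym(V_L)\to\rH^0(\Gamma_L(R))$ be the map given by acting on $1$. We claim that its image is $R_L$. Indeed, $\rH^0(\Gamma_L(R))$ embeds in $\prod_hT^L(h)$, and
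\[
T^L(h)=\Sym_C\rH^0(f^{-1}(X_h),f^*L).
\]
The composite of $\rho$ with this embedding factors through $T_L$. For each closed point $w\in W$ there is $h\in\Omega$ with $f(Z_w)\subset X_h$, and then $T_L\to T^L(h)$ is an isomorphism after localizing at $w$. So $T_L\to\prod_hT^L(h)$ is injective, which proves the claim.

We next choose $d_1$ so that every $L=\cO(d)\otimes P$ with $d\ge d_1$ and $P$ nef has the following properties:
\begin{enumerate}
\item[(i)] $L$ is separating;
\item[(ii)] $\rH^t(X^{(n)},\widetilde R_n\otimes L^{(n)})=0$ for $t>0$ and $n\le c$;
\item[(iii)] $\rho$ is surjective in degrees $n\le c$.
\end{enumerate}
By Theorem~\ref{thm:fujita} and Mumford's regularity lemma, $L\otimes\cO(-r)$ is globally generated for large $d$, uniformly in $P$. Since $\cO(r)$ is separating, this gives (i). Property (ii) is Theorem~\ref{thm:fujita} on $X^{(n)}$, for finitely many $n$. For (iii), note that $\widetilde R_n$ is a quotient of the sheaf $q_*\cO_{X^n}$ associated to $\bT^n$, and that $\rH^0(q_*\cO_{X^n}\otimes L^{(n)})=V_L^{\otimes n}$. Now apply Theorem~\ref{thm:fujita} to the kernel of $q_*\cO_{X^n}\to\widetilde R_n$.

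Fix such an $L$, and put $K=\Gamma_L(R)$. We show by induction on $n$ that $\rH^t(K)_n=0$ for $t>0$. For $n\le c$ this is (ii). Let $n>c$. The degree $n$ part of $K\otimes\lw^\bullet V_L$ contains $K_n$ as a subcomplex. The quotient is filtered by the complexes $K_{n-a}\otimes\lw^aV_L[a]$ with $a\ge1$. By induction, these have cohomology only in negative cohomological degrees. So for $t>0$ we have
\[
\rH^t(K)_n=\rH^t(K\otimes\lw^\bullet V_L)_n,
\]
and the right side vanishes because $n+t>c\ge\reg K$.

Thus $K$ is quasi-isomorphic to $\rH^0(K)$, which therefore has regularity $\le c$. In particular it is generated in degrees $\le c$, so $\rho$ is surjective by (iii). Hence $R_L=\rH^0(K)$, and $\reg R_L\le c$.
\end{proof}

We record for later use that, by \eqref{eq:cech}, the proof also shows
\begin{equation}\label{eq:euler}
\dim_\bk(R_L)_n=\chi(X^{(n)},\widetilde R_n\otimes L^{(n)})
\end{equation}
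for all $n\ge 0$ and all $L$ as in the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W=X^r$, let $Z$ be the disjoint union of $r$ copies of $W$, and let $f$ be the $i$th projection on the $i$th copy. By the K\"unneth formula, $\rH^0(W,\Sym(\pi_*f^*L))$ is the $r$th tensor power of $\bigoplus_m\rH^0(X,L^m)$. So $R_L=\Sec_r(L)$, and Theorem~\ref{thm:family} applies.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Cactus varieties}\label{ss:cactus}

\begin{proof}[Proof of Theorem~\ref{thm:cactus}]
In each case we apply Theorem~\ref{thm:family} to a suitable family. The $r$th cactus variety is the closure of the union of the spans of all subschemes of length at most $r$; here we take the universal family over $W=\coprod_{k\le r}\Hilb^k(X)_{\mathrm{red}}$. For the join of $X_1,\dots,X_r$, take $W=X_1\times\dots\times X_r$ and define $Z$ as in the proof of Theorem~\ref{thm:main}. For the tangential variety, let $W$ be the total space of the tangent bundle, and let $f\colon W\times\Spec\bk[\epsilon]/(\epsilon^2)\to X$ be the tautological map.
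\end{proof}

\begin{remark}
Theorem~\ref{thm:family} allows $W$ to be non-reduced. So it also applies to the scheme structure on the cactus variety that comes from the full Hilbert scheme.
\end{remark}

\subsection{Hilbert functions}\label{ss:hilb}

\begin{proof}[Proof of Theorem~\ref{thm:hilb}]
Take $c$ and $d_1$ from the proof of Theorem~\ref{thm:main}, and let $d\ge d_1$. The ring $\Sec_r(\cO(d))$ has Krull dimension at most $\delta=r(\dim X+1)$ and regularity at most $c$. So for $n>c$, its Hilbert function agrees with a polynomial in $n$ of degree less than $\delta$. By Lagrange interpolation, there are polynomials $p_1,\dots,p_\delta$, independent of $d$, such that
\[
\dim_\bk\Sec_r(\cO(d))_n=\sum_{i=1}^{\delta}p_i(n)\dim_\bk\Sec_r(\cO(d))_{c+i}\qquad(n>c).
\]
By \eqref{eq:euler}, each dimension on the right is the value at $d$ of the Hilbert polynomial of the coherent sheaf $\widetilde R_{c+i}$ with respect to the ample line bundle $\cO(1)^{(c+i)}$. The right side is therefore a polynomial in $d$ and $n$.
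\end{proof}

\end{document}
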